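# Siegel disks and a dimension gap for Julia sets of measure zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct quadratic polynomials with a Siegel disk of bounded type whose Julia set has Hausdorff dimension strictly between its hyperbolic dimension and 2. In the sense of dimension, most points of these Julia sets converge to the boundary of the Siegel disk and stop returning to large scale.

## 1. Introduction

This paper grew out of the question of how many orbits in a Julia set of Lebesgue measure zero can fail to return to large scale.

For $S$-unimodal maps without periodic attractor, Martens [Ma] proved a dichotomy. Either almost every point has arbitrarily small neighborhoods which are mapped with bounded distortion to a fixed scale (the Markov property), or almost every point converges to the critical limit set. For a rational map the points of the first kind form the radial Julia set. Its dimension is the hyperbolic dimension $\mathrm{HD}_{hyp}$ [Sh1], [Mc2]. When the Julia set $J$ has measure zero, the natural form of the Markov property is therefore
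$$\mathrm{HD}_{hyp}=\mathrm{HD}(J).$$

This equality holds for non-recurrent maps [U], under summability conditions [GS], and for Feigenbaum maps with $J$ of area zero [AL1]. It fails for some transcendental maps [UZ]. The first rational maps for which it fails were found by Avila and Lyubich [AL2], and their Julia sets have positive area. They suggested in [AL2, §1] that the equality might hold for every rational map whose Julia set has area zero. It does not, already in degree two.

Let $f_\theta(z)=e^{2\pi i\theta}z+z^2$.

**Theorem A.** *There are quadratic irrationals $\theta$ such that*
$$\mathrm{HD}_{hyp}(f_\theta)<\mathrm{HD}(J(f_\theta))<2.$$

The last inequality holds for every $\theta$ of bounded type [Mc1]. The first one follows from two estimates.

**Theorem B.** *There are an integer $N$ and constants $M,C,c>0$ with the following property for all large $L$. Put*
$$q=\Big(\frac{N+\sqrt{N^2+4}}2\Big)^L,\qquad A=\lceil e^{Mq}\rceil .$$
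*Suppose the partial quotients of $\theta$ satisfy $a_n\in[A,2A]$ when $L+1$ divides $n$, and $a_n=N$ otherwise. Then*
$$\mathrm{HD}_{hyp}(f_\theta)\le 2-\frac{cL}{q},\qquad \mathrm{HD}(J(f_\theta))\ge 2-\frac Cq .$$

For these maps the boundary of the Siegel disk $\Delta$ is the critical limit set. It attracts $J$ in the way a wild Cantor attractor attracts the interval, with dimension in place of measure.

**Theorem C.** *For $\theta$ as in Theorem B and $L$ large, the points of $J$ whose orbits do not converge to $\partial\Delta$ form a set of Hausdorff dimension strictly less than $\mathrm{HD}(J)$.*

The mechanism is as follows. A large partial quotient cuts deep fjords into $\Delta$. An orbit which starts $L$ renormalization levels higher falls deep into a fjord with a probability that is bounded below independently of $L$. It is then expanded by a factor $e^{cq}$ and comes out $L+1$ levels lower. Repeating this forever gives the lower bound. An orbit in a hyperbolic set has to climb back up, and at every level it risks falling into $\Delta$. So it obtains the same expansion only with probability $e^{-cL}$.

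The fingers and fjords produced by such rotation numbers are those of Buff and Chéritat [BC]. The use of the preimages of $\Delta$ as holes, seen in the hyperbolic metric of the complement of $\overline\Delta$, is McMullen's [Mc1]. The comparison of descending and escaping probabilities comes from [AL1], [AL2]. Uniformity in $L$ rests on the renormalization theory of Inou and Shishikura, quoted in Theorem 2.1.

The constants $N$ and $L$ are not explicit, and nothing is claimed about the golden mean. An appendix collects the basic notions.

## 2. Renormalization and lifts

Let $P(z)=z(1+z)^2$. It has critical point $-1/3$ and critical value $-4/27$. Put $b_0=\frac4{27}e^{-4\pi}$. Let $V'$ be $P^{-1}(D(0,\frac4{27}e^{4\pi}))$ with two sets removed: the half-line $(-\infty,-1]$, and the closure of the component of $P^{-1}(D(0,b_0))$ containing $-1$. Let $V\Subset V'$ be the Jordan domain of [IS], and fix $V''$ with $V\Subset V''\Subset V'$.

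The class $\mathcal F_\alpha$ consists of the maps
$$g(w)=P\circ\varphi^{-1}(e^{2\pi i\alpha}w),\qquad \varphi\text{ univalent on }V',\quad\varphi(0)=0,\quad\varphi'(0)=1.$$
The domains corresponding to $V,V'',V'$ are denoted by $U,U'',U'$. The class is compact. On $U''$ we have $|g(w)|\asymp|w|$ and $g'$ is bounded.

We also admit the quadratic polynomial with multiplier $e^{2\pi i\alpha}$ at $0$ and critical value $-4/27$. For it, all three domains are one large disk. From now on $f$ is $f_\theta$ in this normalization. Put
$$\mathrm{Exp}(\zeta)=-\tfrac4{27}\,\overline{e^{2\pi i\zeta}}.$$

The construction is based on the following known results. Items 1 and 2 are due to Inou and Shishikura [IS]; see [BC, §1.5] and [Ch]. For item 3 see [CS]. Items 4 and 5 are the standard estimates on perturbed Fatou coordinates [Sh2], [Ch]. For item 6 see [BC] and [SY].

**Theorem 2.1.** *There are $\alpha_*,s_0,k,K>0$ such that the following holds for $0<\alpha<\alpha_*$ and $g\in\mathcal F_\alpha$.*

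1. *The map $g$ has a second fixed point $\sigma$, with $|\sigma|\asymp\alpha$. There is a petal $\mathcal P\subset U\setminus\{0\}$ on which a branch of $\arg w$ varies by less than $K$. There is a conformal map $\Phi:\mathcal P\to\{0<\operatorname{Re}\zeta<1/\alpha-k\}$ with $\Phi(-4/27)=1$ and $\Phi\circ g=\Phi+1$. If $g$ tends to a parabolic map, $\Phi$ tends to its attracting Fatou coordinate.*

2. *There is a map $\mathcal Rg\in\mathcal F_{\{1/\alpha\}}$ with the following property. Suppose $\operatorname{Re}\Phi(w)\le1/\alpha-2k$ and $W=\mathrm{Exp}\,\Phi(w)$ lies in the domain $U'$ of $\mathcal Rg$. Then the orbit of $w$ stays in $U$ until it returns to $\{\operatorname{Re}\Phi<2\}$, at most $4k$ iterates after passing $\operatorname{Re}\Phi=1/\alpha-2k$. The return point projects to $\mathcal Rg(W)$.*

3. *The same holds for a return map $G$ defined near $W=\infty$. In the coordinate $(4/27)^2/W$ it has the form $P\circ\varphi^{-1}(\mu\,\cdot)$, with $\varphi$ as above and $1/K\le|\mu|\le K$.*

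4. *Let $\zeta=\Phi(w)$ and $1\le\operatorname{Re}\zeta\le1/\alpha-2k$. Then $|\Phi'(w)|\asymp |w|^{-1}|w-\sigma|^{-1}$, and*
$$|w|\asymp|w-\sigma|\asymp1/\operatorname{dist}(\zeta,\{0,1/\alpha\})\quad\text{if }|\operatorname{Im}\zeta|\le1/\alpha,$$
$$|w|\asymp\alpha e^{-2\pi\alpha\operatorname{Im}\zeta},\quad |w-\sigma|\asymp\alpha\quad\text{if }\operatorname{Im}\zeta\ge1/\alpha .$$
*If $\operatorname{Im}\zeta\le-1/\alpha$ then $|w|\asymp\alpha$, and $w\to\sigma$ as $\operatorname{Im}\zeta\to-\infty$.*

5. *For every $k_1$ there is $k_2$ such that, for $\alpha$ small, every orbit segment of length $k_2$ in $D(0,s_0)\setminus\{0,\sigma\}$ meets $\{k_1\le\operatorname{Re}\Phi\le1/\alpha-k_1\}$.*

6. *Let $\theta$ be of bounded type with all $a_n>1/\alpha_*$. Put $f_0=f$ and $f_{n+1}=\mathcal Rf_n$. Let $\alpha_n$ be the rotation number and $\Delta_n$ the Siegel disk of $f_n$. Then $\overline{\Delta}_n\subset U_n$ and $-4/27\in\partial\Delta_n$. Every point of $\overline\Delta_n\setminus\{0\}$ enters $\{1\le\operatorname{Re}\Phi_n\le1/\alpha_n-2k\}$ within $4k$ iterates. A point of $\mathcal P_n$ lies in $\Delta_n$ if and only if its projection lies in $\Delta_{n+1}$. If $e^{-\rho_n}$ is the modulus of the linearizing map $\Delta_n\to\mathbb D$, then $\rho_{n+1}\circ\mathrm{Exp}\circ\Phi_n=\rho_n/\alpha_n$.*

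We call $n$ the *level*. The first lemma says that the lower end of the petal repels at a definite rate.

**Lemma 2.2.** *There is a universal $c>0$ with $|\mu|\ge1+c$.*

*Proof.* The inverse branch of $\mathcal Rg$ fixing $0$ is univalent on $\{|W|<4/27\}$. The inverse branch of $G$ fixing $\infty$ is univalent on $\{|W|>4/27\}$. Let $D_1,D_2$ be their images.

These domains are disjoint. Indeed, after returning to the petal an orbit keeps the same value of $\operatorname{Im}\Phi$ for a long time, so it cannot return to both $\operatorname{Im}\Phi>0$ and $\operatorname{Im}\Phi<0$.

The product of the conformal radii of $D_1$ at $0$ and of $D_2$ at $\infty$ is $1/|\mu|$. By Grötzsch's inequality it is at most $1$, with equality only for round disks. For every map in the class, $D_1$ has a corner at the critical point. Compactness gives the claim. ∎

Now fix a universal $R$ so large that all the domains $U''$ lie in $D(0,R/4K)$ and, for $|W|\ge R/4K$,
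$$\frac{|W|}{2K}\le|G(W)|\le\frac{|W|}{1+c/2},\qquad \frac{WG'(W)}{G(W)}=1+O(1/|W|).$$
Then every $G$-orbit starting in $\{|W|>R\}$ enters the annulus $R/2K\le|W|\le R$. Up to that moment its derivative in the coordinate $\log W$ is comparable to $1$.

**Lemma 2.3.** *There is a universal $\delta>0$ such that, if $\alpha_n$ is small enough, every $w$ with $s_0\le|w|\le R$ has one of two properties.*

1. *Within $1/\delta$ iterates, and without leaving $U_n''$, its orbit reaches $\{\operatorname{Re}\Phi_n\ge1,\ |\Phi_n|\le1/\delta\}$.*
2. *It is joined to the circle $|w|=R$ by a path of length at most $1/\delta$ which stays at distance at least $\delta$ from $\Delta_n$.*

*Proof.* Otherwise there are maps $g_i$ as in Theorem 2.1(6), with rotation numbers tending to $0$, and points $w_i$ for which both properties fail with $\delta=1/i$. We may assume that $g_i$ tends to a parabolic map $g$, that $w_i\to w$, and that the closed Siegel disks converge to a compact set $Z\subset\overline U$ with $g(Z)\subset Z$.

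By items 2, 4 and 6 of Theorem 2.1, a point of the closed Siegel disk at a definite distance from $0$ reaches a bounded part of the petal in bounded time. Hence $Z\setminus\{0\}$ lies in the parabolic basin of $g$.

Let $\hat Z$ be $Z$ together with its bounded complementary components. By the maximum principle $g(\hat Z)\subset\hat Z$, and the iterates tend to $0$ on these components. So $\hat Z\setminus\{0\}$ also lies in the basin. If $w\in\hat Z$, the first property holds for $w_i$ with $i$ large. If $w\notin\hat Z$, the second one does. ∎

A point with $s_0\le|w|\le R$ and the second property is called **exposed**. Taking $\delta$ small, all points of the annulus $R/2K\le|w|\le R$ are exposed.

Next fix $k_1$, large compared with $k$, $K$, $\delta^{-2}$ and with the variation of the argument along the universal paths of Section 4. Put
$$\Sigma_n=\{w\in\mathcal P_n:\ k_1\le\operatorname{Re}\Phi_n(w)\le1/\alpha_n-k_1\}.$$
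Then fix $N$, large compared with all previous constants. Theorem 2.1(5) and Lemma 2.3 give the following.

**Corollary 2.4.** *Every $w\ne0,\sigma_n$ with $|w|\le R$ reaches, in a bounded number of iterates inside $U_n''$, a point which is exposed or lies in $\Sigma_n$.*

The levels are related to the plane of $f$ by lifts. A **lift of level $n$** is a conformal or anticonformal germ
$$\Psi=\chi_0\circ\dots\circ\chi_{n-1},\qquad\chi_i=\Phi_i^{-1}\circ\mathrm{Exp}^{-1},$$
in which each branch of $\mathrm{Exp}^{-1}$ takes a value with real part in $[k_1/2,\,1/\alpha_i-k_1/2]$. It is *central* if these real parts lie in $[k_1,1/\alpha_i-k_1]$. The lift of level $0$ is the identity.

**Lemma 2.5.** *Let $\Psi$ be a lift of level $n\ge1$ at $w$.*

1. *As a function of $\xi=\log w'$, it continues univalently to the strip $|\operatorname{Im}(\xi-\log w)|<k_1$. If $\Psi$ is central, the continuation is a lift at every point.*
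2. *The continuation takes a value in $\Delta$, or in $\overline\Delta$, exactly when $w'$ lies in $\Delta_n$, or in $\overline\Delta_n$.*
3. *Near any point of the strip with $w'\in U_n'$ we have $f^m\circ\Psi=\Psi'\circ f_n$ for some $m\ge1$ and some central lift $\Psi'$. The same holds with $G$ in place of $f_n$ if $|w'|>R$.*

*Proof.* The innermost real part changes by at most $k_1/2\pi$. All the others change by at most $K$, because $\chi_i$ takes values in $\mathcal P_i$. This proves 1. Statement 2 is Theorem 2.1(6). Statement 3 follows by induction on $n$: follow the $f_{n-1}$-orbit given by Theorem 2.1(2) or (3), and continue it into $\Sigma_{n-1}$. ∎

We say that $x$ **is at** $(n,w)$ if $f^m(x)=\Psi(w)$ for some $m\ge0$ and some lift $\Psi$ of level $n$. Then $w$ is locally a function of $x$. The **scale** of this position is
$$r=|dx/d\log w|.$$
If $x$ is at $(n,w)$, we can make the following moves without decreasing $m$.

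- *Step:* replace $w$ by $f_n(w)$ if $w\in U'_n$, or by $G(w)$ if $n\ge1$ and $|w|>R$.
- *Descent:* pass to $(n+1,\mathrm{Exp}\,\Phi_n(w))$ if $k_1/2\le\operatorname{Re}\Phi_n(w)\le1/\alpha_n-k_1/2$.
- *Ascent:* pass to $(n-1,\chi_{n-1}(w))$ if $n\ge1$.

Steps, ascents, and descents from $\Sigma_n$ keep central lifts central. By Theorem 2.1(4), a descent divides the scale by a factor comparable to $1/|w-\sigma_n|$.

## 3. Fingers and fjords

Let $s>0$ be small, depending on $N$. Put $S=\log(1/s)$ and $M=10S$, and let $\theta$ be as in Theorem B. Once $s$ is fixed, constants may depend on $N$ and $s$. They never depend on $L$, on $\theta$ or on the level.

A level $n$ is *large* if $a_{n+1}\ge A$. It is a *top* level if $L+1$ divides $n$. Given $n$, let $\nu\ge n$ be the first large level, and put
$$Q_n=(\alpha_n\cdots\alpha_{\nu-1})^{-1},\qquad Q_\nu=1.$$
Then $Q_n\ge NQ_{n+1}$ for $n<\nu$, and $q/2\le Q_n\le2q$ at a top level.

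At a top level the Brjuno sum of $\alpha_n$ is $O(\log N+q^{-1}\log A)$. By Yoccoz's theorem,
$$\Delta_n\supset D(0,c_0),\qquad \log(1/c_0)=O(S),\qquad\text{for every top level }n. \tag{3.1}$$

The next lemma shows that near the circle $|w|=s$ both the fingers of $\Delta_n$ and the fjords between them fill a definite part of the area.

**Lemma 3.1.** *Let $-S-1\le\operatorname{Re}\xi\le-S$. There are a point $\xi_\nu$ and a univalent map $u:D(\xi_\nu,10)\to D(\xi,10)$ with $u(\xi_\nu)=\xi$, such that steps and descents lead from $(n,e^{u(\eta)})$ to $(\nu,e^\eta)$. The number $t=e^{\operatorname{Re}\xi_\nu}$ satisfies*
$$\tfrac12Q_nS\le\log(1/t)\le2Q_nS .$$
*Moreover, $D(\xi_\nu,5)$ contains disks $D^+$ and $D^-$ of definite radius such that, for $\eta\in D^\pm$,*
$$e^\eta\in\Sigma_\nu,\qquad\pm\operatorname{Im}\Phi_\nu(e^\eta)\asymp1/t .$$

*Proof.* Consider a level which is not large and a point $w$ with $|w|\le s$. By Theorem 2.1(5), a bounded number of steps brings $w$ into the strip $\Sigma$ of that level. In the coordinate $\log w$ these steps are close to translations. By Theorem 2.1(4), the descent then gives a point $W$ with
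$$\log(1/|W|)=\alpha^{-1}\big(\log(1/|w|)+O(1)\big),$$
where $O(1)$ depends only on $N$.

In logarithmic coordinates the inverse of the descent is defined on the disk of radius $10$ and has derivative $O(\alpha)$. Composing these inverse maps gives $u$. It also gives $\log(1/t)=Q_n(S+O(1))$, which is the stated estimate if $s$ is small.

In particular $A^{-1/2}\le t\le s$. By Theorem 2.1(4), the rays $\arg\zeta=\pm\pi/4$ contain points $\zeta^\pm$ with $|\Phi_\nu^{-1}(\zeta^\pm)|=t$ and $|\zeta^\pm|\asymp1/t$. The map $\log\Phi_\nu^{-1}$ has derivative comparable to $t$ on $D(\zeta^\pm,c/t)$. The images of these two disks contain $D^+$ and $D^-$. ∎

The points of $D^+$ descend to points $W$ with $\log(1/|W|)\asymp1/t$. For $s$ small this is much larger than $S$. By (3.1) these points lie in $\Delta_{\nu+1}$, and $\rho_{\nu+1}(W)\asymp1/t$. So the corresponding points of level $n$ lie in $\Delta_n$ and satisfy
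$$\tfrac13Q_nS\le\log\rho_{\nu+1}\le3Q_nS. \tag{3.2}$$
We now fix $s$.

If the orbit of $y$ enters $\Delta$, it determines a value of $\rho_0$. Hence it determines $\rho_{\nu+1}=\rho_0/(\alpha_0\cdots\alpha_\nu)$. We say that $y$ is of **class $n$** if (3.2) holds.

**Lemma 3.2.** *A point belongs to at most one class.*

*Proof.* For levels with the same $\nu$, the intervals in (3.2) are disjoint because $N>9$. They all lie in $(0,\log A)$. If $\nu'>\nu$ is another large level, then $\rho_{\nu'+1}\ge A\rho_{\nu+1}$. ∎

## 4. Holes

Let $\Omega=\mathbb C\setminus\overline\Delta$. Let $\iota$ be the involution with $f\circ\iota=f$, and put $\Delta'=\iota(\Delta)\subset\Omega$. An orbit visits $\Delta'$ at most once. If $f^m(y)\in\Delta'$, define the **landing scale** of $y$ by
$$\ell(y)=\operatorname{dist}(f^m(y),\Delta)/|Df^m(y)|.$$
In this section we find, near every exposed position, a definite amount of points whose landing scale is comparable to the scale of that position.

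The set $\overline V$ is compact in $V'$. So there are $b_2>b_1>b_0$ such that no point of modulus less than $b_2$ has a $P$-preimage in $\overline V$ other than the *principal* one, near $0$. Put
$$Y=\{-S-12\le\operatorname{Re}\xi\le\log b_1,\ |\operatorname{Im}\xi|\le12\}.$$
Let $Y^+$ be a slightly larger open rectangle contained in $\{\operatorname{Re}\xi<\log b_2\}$. Write $E(\xi)=e^{\xi+i\vartheta}$, where the angle $\vartheta$ may vary.

A **copy of level $n$** is a univalent map $h$ on $Y^+$ such that $f^m\circ h=\Psi\circ E$ for some $m\ge0$ and some central lift $\Psi$ of level $n$. Each point $h(\xi)$ is then at $(n,E(\xi))$.

**Proposition 4.1.** *Let $x$ be at $(n,w)$ with scale $r$, where $n\ge1$. Suppose that $w$ is exposed or that $|w|>R$. Then there is a copy $h$ of level $n$ such that:*

1. *$h(Y)\subset D(x,Cr)$ and $|h'|\asymp r$ on $Y$;*
2. *$\ell(h(\xi))\asymp r$ for every $\xi\in Y$ with $E(\xi)\in\Delta_n$.*

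*Proof.* If $|w|>R$, steps by $G$ lead to an exposed point and change the scale by a bounded factor. So assume that $w$ is exposed, and write $f^{m_0}(x)=\Psi(w)$.

*A second preimage.* Since $\Delta_n$ connects $0$ to the critical value, it contains a point $y_0=b_1e^{i\vartheta}$. Consider the following loop. It goes from $y_0$ along the circle $|y|=b_1$ to the negative axis, then along that axis towards $-4/27$, once around $-4/27$, and back the same way.

Lift this loop by $f_n$, starting at the principal preimage $z_1$ of $y_0$. We obtain a path $\gamma\subset U_n'\setminus\{0\}$. In the coordinate of $P$ its endpoint $z_0$ lies near $-1$, in a fixed compact subset of $V'\setminus\overline V$.

By compactness of the class, $z_0$ is joined to the circle $|w|=R$ by a path of bounded length at a definite distance from $U_n$. As $w$ is exposed, it is joined to $z_0$ by a path of bounded length at a definite distance from $\Delta_n$. Continue $\Psi$ along this path. By Lemma 2.5(3),
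$$f^m\circ\Psi=\Psi'\circ f_n\quad\text{near }z_0,$$
with $\Psi'$ central.

Continue this identity backwards along $\gamma$. The loop $f_n(\gamma)$ does not wind around $0$, so the germ $\Psi'$ returns to itself. We therefore get two germs $h_0,h_1$ at $\xi_0=\log b_1$, with
$$f^m\circ h_0=f^m\circ h_1=\Psi'\circ E.$$
Here $h_j$ is the continuation of $\Psi$ composed with the branch of $f_n^{-1}\circ E$ through $z_j$.

*Extension of $h_0$.* The germ $h_1$ is defined by the principal branch, so it extends to $Y^+$. It is univalent there, because $\Psi'\circ E$ is. The same holds for $f^i\circ h_1$ with $i\le m$.

Suppose that $\Psi'(E(\xi))\in\overline\Delta$. Then $E(\xi)\in\overline\Delta_n$. Its preimage in $\overline\Delta_n\subset U_n$ must be the principal one. Hence
$$\Psi'(E(\xi))\in\overline\Delta\ \Longrightarrow\ h_1(\xi)\in\overline\Delta, \tag{4.1}$$
and the same holds for $\Delta$.

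In particular $h_1(\xi_0)\in\Delta$, whereas $h_0(\xi_0)\in\Omega$. Let $i<m$ be the largest index for which the germs $f^i\circ h_0$ and $f^i\circ h_1$ differ. Then
$$f^i\circ h_0=\iota\circ f^i\circ h_1,$$
so $f^i\circ h_0$ extends univalently to $Y^+$.

Its image lies in $\Omega$. Otherwise (4.1) would give a point $z\in f^i(h_1(Y^+))$ with both $z$ and $\iota(z)$ in $\overline\Delta$. Since $f$ is injective on $\overline\Delta$, the point $z$ would be critical. This contradicts the univalence of $f^{i+1}\circ h_1$.

As $\Omega$ contains no postcritical point, $h_0$ itself extends to a univalent map $Y^+\to\Omega$. By (4.1) for $\Delta$, we have $f^i(h_0(\xi))\in\Delta'$ whenever $E(\xi)\in\Delta_n$.

*Pulling back.* The lift of the path from $w$ to $z_0$ is covered by a bounded chain of disks of comparable sizes whose doubles lie in $\Omega$. Continue the inverse branch of $f^{m_0}$ that sends $\Psi(w)$ to $x$ along this chain and over $h_0(Y^+)$. Let $h$ be its composition with $h_0$. This is a copy, and the Koebe lemma gives statement 1.

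Let $\xi\in Y$ with $E(\xi)\in\Delta_n$. Since $f^i\circ h_0$ is univalent into $\Omega$, the Koebe lemma gives $\ell(h(\xi))\ge cr$.

For the opposite bound, the continuation of $\Psi$ takes a value in $\Delta$ at bounded distance from $\log z_0$. So $\operatorname{dist}(h_0(\xi),\Delta)\le C|h_0'(\xi)|$. The map $f$ does not contract the hyperbolic metric of $\Omega$. Hence $\ell(h(\xi))\le Cr$. ∎

**Corollary 4.2.** *Let $x$ be at $(n,w)$ with scale $r$, where $w$ is exposed, or $n\ge1$ and $|w|>R$. Then $D(x,Cr)$ contains a set of area at least $cr^2$ on which $\ell\asymp r$. If $n\ge1$, its points can be taken of class $n$.*

*Proof.* Let $n\ge1$. Apply Lemma 3.1 at every point of the unit square
$$Y_0=\{-S-1\le\operatorname{Re}\xi\le-S,\ 0\le\operatorname{Im}\xi\le1\},$$
translated by $i\vartheta$. Each set $u(D(\xi_\nu,5))$ has bounded shape, and $u(D^+)$ fills a definite part of it. By Vitali's covering lemma, the sets $u(D^+)$ fill a definite area in $Y$. Now use (3.2) and Proposition 4.1.

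Let $n=0$. The orbit of $\iota(0)$ never meets the petal, so $\iota(0)$ is exposed by Lemma 2.3. By (3.1) it is the center of a disk of definite size in $\Delta'$. Join $w$ to $\iota(0)$ at a definite distance from $\Delta$, and pull this disk back as before. ∎

## 5. The hyperbolic dimension

We first turn Corollary 4.2 into a condition on dyadic squares. Let $Q$ be a dyadic square of side $r$, and let $CQ$ be the concentric square of side $Cr$.

- $Q$ carries the **mark $n$** if $CQ$ contains an area at least $cr^2$ of points with $\ell\in[r/C,Cr]$, which for $n\ge1$ are of class $n$.
- $Q$ carries the **fjord mark** if $CQ$ contains an area at least $cr^2$ of points with $a\ell\in[r/C,Cr]$, where $a=N$ or $a=A$.

The constants are chosen to fit Corollary 4.2 and Lemma 5.3 below. Let $\mathfrak m(Q)$ be the number of marks carried by $Q$.

A point has one landing scale and at most one class. So it contributes to a bounded number of marks. Hence
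$$\sum_{Q\subset Q_0}\mathfrak m(Q)|Q|\le C|Q_0|$$
for every dyadic square $Q_0$. By the John–Nirenberg inequality,
$$\Big|\Big\{x\in Q_0:\sum_{x\in Q\subset Q_0}\mathfrak m(Q)\ge T\Big\}\Big|\le Ce^{-cT}|Q_0|. \tag{5.1}$$
The constants here do not depend on $L$. We will show that the points of a hyperbolic set collect many marks.

Let $X$ be a hyperbolic set. It is a compact subset of $\Omega$, because the orbit of every point of $\partial\Delta$ accumulates at the critical point.

**Lemma 5.1.** *The levels $n$ for which some $x\in X$ is at a position $(n,w)$ with $|w|\le R$ are bounded.*

*Proof.* In this proof the constants depend on $\theta$. All $\Delta_n$ contain a fixed disk, since $\theta$ has bounded type. So $\log w$ lies at bounded distance from a disk of definite size on which $\rho_n\asymp1$.

The lift maps this disk into the part of $\Delta$ where $\rho_0\asymp\alpha_0\cdots\alpha_{n-1}$. That part tends to $\partial\Delta$ as $n\to\infty$. By the Koebe lemma, $\Psi(w)$ tends to $\partial\Delta$ as well. But $\Psi(w)\in X$. ∎

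Discard the countably many points of $X$ which are at some $(n,\sigma_n)$, and fix a remaining point $x$. We define its itinerary, starting from $(0,x)$. To *settle* a position means the following.

- If $|w|\le R$, make steps as in Corollary 2.4. Stop if the point is exposed. If instead it lies in $\Sigma_n$, descend and continue settling.
- If $|w|>R$, apply $G$ until $|w|\le R$. The point is then exposed, and we stop.

By Lemma 5.1 this procedure ends. From a stop at level $n\ge1$ we ascend, move along the petal to the first point beyond $\Sigma_{n-1}$, and settle again. From a stop at level $0$ we apply $f$ once and settle again. All lifts used are central.

Let $(n_i,w_i)$ be the successive stops and $m_i$ their times. Let $\lambda_\Omega$ be the density of the hyperbolic metric of $\Omega$, and put
$$r_i=\big(\lambda_\Omega(f^{m_i}x)\,|Df^{m_i}(x)|\big)^{-1}.$$
The sequence $r_i$ is non-increasing and tends to $0$. Moreover, $r_i$ is comparable to the scale of the $i$-th stop. Indeed, the lift maps a disk of definite size around $\log w_i$ into $\Omega$, and it takes a value in $\Delta$ at bounded distance.

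Let $j_i$ be the number of descents between stops $i$ and $i+1$. Then
$$n_{i+1}\ge n_i+j_i-1. \tag{5.2}$$
If the last of these descents is made from a point $w$ of level $n$, put $e_i=\log^+(\alpha_n/|w-\sigma_n|)$. If there is no descent, put $e_i=0$.

**Lemma 5.2.** *For $L$ large, $\log(r_i/r_{i+1})\le C\dfrac qL\,(j_i+1)+e_i$.*

*Proof.* We estimate the derivative of each move in logarithmic coordinates.

The ascent, followed by the passage along the petal, ends at bounded distance from the end of the petal. By Theorem 2.1(4) it has bounded derivative, and its endpoint has modulus bounded below. At each level there is a bounded number of further steps. Each has bounded derivative and changes the modulus by a bounded factor; at level $0$ this follows from (3.1). The steps by $G$ contribute a bounded factor in total.

A descent from $w$ contributes a factor comparable to $1/|w-\sigma_n|$. If $\operatorname{Im}\Phi_n(w)<-1/\alpha_n$, the descent leads to $|W|>R$ and is therefore the last one. So, apart from the term $e_i$, each descent contributes at most $C/\max(\alpha_n,|w|)$ to the derivative. This is bounded unless the level is large.

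Consider a descent from a large level. If at least $L/2$ descents precede it since the last stop, we use the bound
$$\log(1/\alpha_n)\le Cq.$$
There are at most $2j_i/L$ descents of this kind.

Otherwise all the preceding descents are from levels which are not large. By Theorem 2.1(4), each of them multiplies $\log^+(1/|w|)$ by at most $N+1$, up to an additive constant. Hence
$$\log(1/|w|)\le C(N+1)^{L/2}\le q/L.$$
There is at most one descent of this kind. Adding the contributions proves the lemma. ∎

**Lemma 5.3.** *At least $ce_i-C$ dyadic squares containing $x$, with sides between $r_{i+1}/C$ and $Cr_i$, carry the fjord mark.*

*Proof.* We may assume that $e_i$ is large. Let the last descent be made from $w$ at level $n$. Write $\alpha=\alpha_n$, $\sigma=\sigma_n$ and $t_0=|w-\sigma|/\alpha=e^{-e_i}$.

By items 4 and 6 of Theorem 2.1, a disk $D(\sigma,2c\alpha)$ is disjoint from $\overline\Delta_n$. So $D(\sigma,c\alpha)$ corresponds, with bounded distortion, to a neighborhood of $x$ of some size $r'$. Since $f$ does not contract $\lambda_\Omega$, we have $r'\le Cr_i$. Also $r_{i+1}\asymp\alpha t_0r'$.

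Let $t_0<t<c/2$. The line $\operatorname{Re}\Phi_n=1/(2\alpha)$ crosses the circle of radius $t\alpha$ around $\sigma$. By Theorem 2.1(4), a disk of radius $c/\alpha$ around the crossing, in the coordinate $\Phi_n$, has size comparable to $t\alpha$.

It corresponds to a set of area comparable to $(tr')^2$ within distance $Ctr'$ of $x$. The points of this set descend to $|W|>R$, with scale comparable to $\alpha tr'$. By Corollary 4.2 and Vitali's lemma, $D(x,Ctr')$ contains an area at least $c(tr')^2$ of points with $\ell\asymp\alpha tr'$. So the square of side about $tr'$ containing $x$ carries the fjord mark. ∎

*Proof of the upper bound in Theorem B.* Divide the stops into *runs*, on each of which $\lfloor\log_2(1/r_i)\rfloor$ is constant. Suppose that a run begins at level $a$ and ends at level $b$.

By (5.2), the level drops by at most one from one stop to the next. So the run contains at least $\max(1,a-b+1)$ different levels. By Corollary 4.2, each of them puts its mark on the square containing $x$ whose size corresponds to the run.

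Consider the first $p$ runs, and let $T_1$ be the number of marks obtained in this way. If the transition leaving a run has $j$ descents and the next run begins at level $a'$, then $j+1\le a'-b+2$ by (5.2). The levels are bounded, so summation gives
$$\sum(j+1)\le\sum(a-b+2)+O_X(1)\le2T_1+O_X(1).$$

Let $r$ be the value of $r_i$ at the start of the next run. Apply Lemma 5.2 to the $p$ transitions which leave a run. This gives
$$\log(1/r)\le C\frac qLT_1+\sum e_i+O_X(1).$$
By Lemma 5.3, $\sum e_i\le C(T_1+T_2)$, where $T_2$ counts the fjord marks on squares containing $x$ with side at least $r/C$.

So for infinitely many $k$, the dyadic squares containing $x$ with side at least $2^{-k}$ carry at least $c(L/q)k-O_X(1)$ marks in total. By (5.1), at most $C_X4^ke^{-c(L/q)k}$ squares of side $2^{-k}$ have this property. Summing over $k$ gives $\mathrm{HD}(X)\le2-cL/q$. ∎

## 6. The Hausdorff dimension

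For the lower bound we use the orbits which never climb back.

**Proposition 6.1.** *Let $h$ be a copy of a top level $n$. There are finitely many copies $h_j$ of level $n+L+1$ such that the sets $h_j(Y)$ are disjoint subsets of $h(Y)$ and*
$$\sum_j|h_j(Y)|\ge c\,|h(Y)|,\qquad\operatorname{diam}h_j(Y)\le e^{-cq}\operatorname{diam}h(Y).$$

*Proof.* Apply Lemma 3.1 at every point of $Y_0$, as in Corollary 4.2, but now use the disks $D^-$. By Vitali's lemma the sets $u(D^-)$ fill a set $Z\subset Y$ of definite area, at a definite distance from $\partial Y$.

If $\xi\in Z$, steps and descents lead from the position of $x=h(\xi)$ to a position $(\nu+1,W)$ with $|W|>R$. Here $\nu+1=n+L+1$. The last descent divides the scale by a factor comparable to $1/t$, and $\log(1/t)\ge qS/4$. Since $|u'|$ is bounded, the scale $r_x$ of this position satisfies
$$r_x\le Ce^{-qS/4}|h'(\xi)|.$$

By Proposition 4.1, the disk $D(x,Cr_x)$ contains the image of $Y$ under a copy of level $\nu+1$, with area comparable to $r_x^2$. For $L$ large these disks lie in $h(Y)$. They cover $h(Z)$. Vitali's lemma selects a finite disjoint subfamily whose total area is comparable to $|h(Y)|$. ∎

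*Proof of the lower bound in Theorem B.* Start with any copy of level $L+1$ and apply Proposition 6.1 repeatedly. We get nested compact sets, all of bounded shape, whose diameters tend to $0$. Each of them meets $J$, because $E(Y)$ contains points inside and outside $\Delta_n$. So their limit set lies in $J$.

Distribute a unit mass by dividing the mass of each set among its children in proportion to their areas. A set of generation $p$ then has mass at most $C^{p+1}$ times its area, normalized by the area of the initial set.

Consider a small disk of radius $r$. The maximal sets of diameter at most $r$ which meet it are disjoint, and they lie in the concentric disk of radius $2r$. Their generations are at most $1+C\log(1/r)/q$. Hence the mass of the disk is $O(r^{2-C/q})$, and $\mathrm{HD}(J)\ge2-C/q$. ∎

*Proof of Theorem A.* Take $L$ with $cL>C$, and let all the large partial quotients equal $A$. Then $\theta$ is a quadratic irrational. Theorem B gives the first inequality, and [Mc1] gives the second. ∎

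*Proof of Theorem C.* Suppose the orbit of $z\in J$ does not converge to $\partial\Delta$. Then it is infinitely often at a definite distance from the postcritical set, so $z$ is a radial point. By [Mc2] the radial points have dimension $\mathrm{HD}_{hyp}$, which is smaller than $\mathrm{HD}(J)$. ∎

## Appendix: Basic notions

1. Area is denoted by $|\cdot|$ when applied to a set. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. Univalent maps may be conformal or anticonformal.

2. A *hyperbolic set* is a compact forward invariant set on which some iterate is uniformly expanding. The *hyperbolic dimension* is the supremum of the Hausdorff dimensions of the hyperbolic sets. A point of $J$ is *radial* if it has arbitrarily small neighborhoods which are mapped univalently by iterates onto disks of a fixed size.

3. An irrational number has *bounded type* if its partial quotients are bounded. In that case $\partial\Delta$ is a Jordan curve containing the critical point, it equals the postcritical set, and $f$ acts on $\overline\Delta$ as a rotation (Douady, Ghys, Herman, Świątek; see [Mc1]).

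4. The map $f:\Omega\setminus\iota(\overline\Delta)\to\Omega$ is a covering, so it does not contract the hyperbolic metric of $\Omega$. On bounded sets, $\lambda_\Omega(z)\asymp1/\operatorname{dist}(z,\Delta)$ with universal constants. Inverse branches of iterates are univalent on simply connected subdomains of $\Omega$.

**Koebe Lemma.** *A univalent map has bounded distortion on each compact subset of its domain. The bound depends only on that subset and the domain.*

**Yoccoz's Theorem** [Y]. *A map which is univalent on $D(0,r)$ and fixes $0$ with multiplier $e^{2\pi i\alpha_0}$ has a Siegel disk containing $D(0,cre^{-B})$. Here $c$ is universal and $B=\sum_{i\ge0}\alpha_0\cdots\alpha_{i-1}\log(1/\alpha_i)$ is the Brjuno sum.*

**John–Nirenberg Inequality** [JN]. *Let $\mathfrak m\ge0$ be a function on dyadic squares with $\sum_{Q\subset Q_0}\mathfrak m(Q)|Q|\le C_0|Q_0|$ for every $Q_0$. Then (5.1) holds, with constants depending only on $C_0$.*

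## References

[AL1] A. Avila, M. Lyubich, *Hausdorff dimension and conformal measures of Feigenbaum Julia sets*, J. Amer. Math. Soc. 21 (2008).

[AL2] A. Avila, M. Lyubich, *Lebesgue measure of Feigenbaum Julia sets*, Ann. of Math. 195 (2022); arXiv:1504.02986.

[BC] X. Buff, A. Chéritat, *Quadratic Julia sets with positive area*, Ann. of Math. 176 (2012).

[Ch] D. Cheraghi, *Typical orbits of quadratic polynomials with a neutral fixed point: non-Brjuno type*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[CS] D. Cheraghi, M. Shishikura, *Satellite renormalization of quadratic polynomials*, arXiv:1509.07843.

[GS] J. Graczyk, S. Smirnov, *Non-uniform hyperbolicity in complex dynamics*, Invent. Math. 175 (2009).

[IS] H. Inou, M. Shishikura, *The renormalization for parabolic fixed points and their perturbation*, preprint (2008).

[JN] F. John, L. Nirenberg, *On functions of bounded mean oscillation*, Comm. Pure Appl. Math. 14 (1961).

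[Ma] M. Martens, *Distortion results and invariant Cantor sets of unimodal maps*, Ergodic Theory Dynam. Systems 14 (1994).

[Mc1] C. McMullen, *Self-similarity of Siegel disks and Hausdorff dimension of Julia sets*, Acta Math. 180 (1998).

[Mc2] C. McMullen, *Hausdorff dimension and conformal dynamics II*, Comment. Math. Helv. 75 (2000).

[Sh1] M. Shishikura, *The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets*, Ann. of Math. 147 (1998).

[Sh2] M. Shishikura, *Bifurcation of parabolic fixed points*, in The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press (2000).

[SY] M. Shishikura, F. Yang, *The high type quadratic Siegel disks are Jordan domains*, J. Eur. Math. Soc.

[U] M. Urbański, *Rational functions with no recurrent critical points*, Ergodic Theory Dynam. Systems 14 (1994).

[UZ] M. Urbański, A. Zdunik, *The finer geometry and dynamics of the hyperbolic exponential family*, Michigan Math. J. 51 (2003).

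[Y] J.-C. Yoccoz, *Petits diviseurs en dimension 1*, Astérisque 231 (1995).
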